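\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OC}{\mathcal{O}}
\newcommand{\AC}{\mathcal{A}}
\newcommand{\BC}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EC}{\mathcal{E}}
\newcommand{\FC}{\mathcal{F}}
\newcommand{\LC}{\mathcal{L}}
\newcommand{\TC}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\dup}{\mathbf{d}}
\newcommand{\dhh}{\mathbf{h}}
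\newcommand{\ddown}{\mathbf{z}}
\newcommand{\uw}{\underline{w}}
\newcommand{\uj}{\underline{j}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\pr}{pr}

\title{The $\sltwo$-adapted Soergel categorification theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the $\sltwo$-adapted Soergel categorification conjecture of Elias and Qi, and its analogue for Khovanov--Lauda--Rouquier algebras of every symmetric type. This produces new bases of the Hecke algebra of $S_n$ and of $U_q^+(\mathfrak g)$. Their structure constants are characters of $SL_2$, and they expand positively in the $p$-canonical basis for all primes $p$ at once.
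\end{abstract}

\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

\subsection{$\sltwo$ decompositions}

Elias and Qi \cite{EQ} discovered that $\sltwo$ acts by derivations $(\dup,\dhh,-\ddown)$ on the Hecke category of $S_n$ and on simply laced Khovanov--Lauda--Rouquier (KLR) algebras. On $R=\Bbbk[x_1,\dots,x_n]$ the action is
\[ \dup=\sum x_k^2\,\partial/\partial x_k,\qquad \ddown=\sum \partial/\partial x_k , \]
and $\dhh$ is the degree operator.

Idempotents are rarely killed by these derivations. Direct sum decompositions must therefore be replaced by filtrations, and sometimes no compatible filtration exists. In $S_8$ there is a Bott--Samelson bimodule with two summands which the action does not allow one to separate \cite[Example 3.10]{EQ}. The main conjecture of Elias and Qi \cite[Conjecture 3.11]{EQ} predicts that Soergel's categorification theorem nevertheless survives, with new objects $D_w$ in place of the indecomposable Soergel bimodules. Our first theorem is this conjecture. The terminology is recalled in \S\ref{subsec:conj}.

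\begin{thm}\label{thm:main}
Let $\Bbbk$ be a field of characteristic zero. There are Soergel bimodules $D_w$, $w\in S_n$, with compatible $\sltwo$ actions, which have the following properties.
\begin{enumerate}
\item Every Bott--Samelson object has an $\sltwo$-antastic filtration with subquotients $U\ot D_y$, for various $y\in S_n$ and finite-dimensional $\sltwo$ representations $U$.
\item If $\uw$ is a reduced expression for $w$, one subquotient $D_{\uw}$ of $\BS(\uw)$ is isomorphic to $D_w$, and all the others have $y<w$. Rex moves produce isomorphisms between the $D_{\uw}$ for the different reduced expressions of $w$.
\item $D_w$ is $\sltwo$-indecomposable in the cofibrant Karoubi envelope, and it is not isomorphic to $U\ot D_y$ for any $y\neq w$.
\end{enumerate}
\end{thm}

\begin{rem}\label{rem:indec}
In (3), indecomposability means that no nontrivial $\sltwo$ submodule idempotent has its image in the cofibrant Karoubi envelope. Some restriction on the image is implicit in \cite{EQ}. Without one, their first example of an $\sltwo$-indecomposable object, $B_sB_s$, would be decomposable (Remark \ref{rem:unbalanced}). We make no claim about submodule idempotents whose image leaves the envelope, beyond Lemma \ref{lem:balanced}.
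\end{rem}

The conjecture defines $D_w$ inductively, but there is a closed description. Orient braid moves by $s_{i+1}s_is_{i+1}\to s_is_{i+1}s_i$, and allow commutations in both directions. Up to commutations, the reduced expressions of $w$ then have one source and one sink, as in Manin--Schechtman theory \cite{MS,EThick}.

\begin{thm}\label{thm:rex}
$D_w$ is the image of any oriented rex move from the source to the sink. In particular this image is a direct summand. If $w$ is $321$-avoiding, then $D_w$ is the entire Bott--Samelson bimodule.
\end{thm}

The example in $S_8$ is $321$-avoiding, so the theorem accounts for it with no computation. For the longest element, the image of this rex move was identified by Elias \cite{EThick}. Libedinsky \cite{LibNew} built bases from images of rex moves for extra-large Coxeter groups, and he suggested in \cite[\S 6.3]{LibGentle} that such a basis for $S_n$ ought to bear on the $p$-canonical basis.

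\subsection{New canonical bases}

Let $\Lambda=\Z[q+q^{-1}]$, the representation ring of $SL_2$. The purpose of the conjecture in \cite{EQ} is to categorify a $\Lambda$-form of the Hecke algebra by a triangulated category, whose construction is left open there. We construct one. Write $b_w$ and ${}^pb_w$ for the Kazhdan--Lusztig and $p$-canonical bases \cite{JW}, and $d_w$ for the class of $D_w$.

\begin{thm}\label{thm:basis}
Let $\Bbbk$ have characteristic zero.
\begin{enumerate}
\item The objects $U\ot\BS(\underline x)$ generate a monoidal triangulated category $\TC_n$, which has a bounded $t$-structure with simple objects $U\ot D_w$ for $U$ irreducible. It has a semiorthogonal decomposition into $n!$ copies of $D^b(\Rep SL_2)$.
\item $K_0(\TC_n)$ is the $\Lambda$-subalgebra of the Hecke algebra generated by the $b_s$. It has the $\Lambda$-basis $\{d_w\}$, whose structure constants are characters of $SL_2$.
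\item For every prime $p$ we have $d_w\in{}^pb_w+\sum_{y<w}\N[q^{\pm1}]\,{}^pb_y$.
\end{enumerate}
\end{thm}

Thus a single basis, defined in characteristic zero, bounds all the $p$-canonical bases. If $D_w$ is an indecomposable bimodule, then ${}^pb_w=b_w$ for every $p$. This confirms the suspicion in \cite[\S 3.4]{EQ} that the $\sltwo$ action detects torsion.

Elias and Qi also expected a version of their conjecture for KLR algebras, but did not formulate it. The following theorem provides one. In simply laced type the $\sltwo$ action in it is theirs.

\begin{thm}\label{thm:KLR}
Let $\mathfrak g$ be a symmetric Kac--Moody algebra, and let $\Bbbk$ have characteristic zero. There is a family $\{D_b\}$ of graded projective KLR modules with compatible $\sltwo$ actions such that:
\begin{enumerate}
\item Every product of generators $E_{j_1}\circ\dots\circ E_{j_n}$, and every product $D_{b'}\circ D_{b''}$, has an $\sltwo$-stable filtration with subquotients $U\ot D_b$, where $U$ is finite-dimensional.
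\item The classes $d_b$ form a basis of $U_q^+(\mathfrak g)$. Their $\Lambda$-span is the $\Lambda$-subalgebra generated by the divided powers.
\item For every prime $p$, each $d_b$ is an $\N[q^{\pm1}]$-combination of classes of indecomposable projective KLR modules in characteristic $p$.
\end{enumerate}
\end{thm}

By (3) and Williamson's example \cite{Wil}, this basis differs from Lusztig's canonical basis already in type $A_5$.

\subsection{The projective line}

The operators $\dup,\dhh,\ddown$ on $\Bbbk[x]$ are the vector fields of M\"obius transformations. They do not integrate to an action on $\A^1$, but they do on $\PP^1$. We therefore extend bimodules to $SL_2$-equivariant sheaves over $(\PP^1)^n$. The \emph{core} of a morphism space, meaning its largest finite-dimensional subrepresentation, becomes a space of global sections.

Bott--Samelson bimodules extend to \emph{trivial} vector bundles, much like the Ulrich sheaves of \cite{ES}. This places them in an abelian category of finite length, and the filtrations we want are Jordan--H\"older filtrations. The real problem is to show that there are only $n!$ simple objects. We solve it with an adjunction between adding and removing a strand (Theorem \ref{thm:adj}). This adjunction is false for bimodules. It holds for sheaves because the error terms are twisted by $\OC(-1)$, which has no cohomology.

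\begin{rem}
Sheaves of Hecke algebras over products of curves go back to \cite{GKV}. The core of the nilHecke algebra was found in \cite[Theorem 1.9]{EQ}. Khovanov, Martinez and Zhou \cite{KMZ} recently studied it by means of the involution $x_k\mapsto x_k^{-1}$, which in our language is a change of chart.
\end{rem}

\subsection{Outline}

In \S\ref{sec:basics} we collect some facts on sheaves. In \S\ref{sec:hecke} we build the abelian category for $S_n$ and classify its simple objects. Theorems \ref{thm:main}, \ref{thm:rex} and \ref{thm:basis} are deduced in \S\ref{sec:decomp}. Theorem \ref{thm:KLR} is proved in \S\ref{sec:KLR}.

\section{Sheaves on products of projective lines}\label{sec:basics}

From now on $\Bbbk$ is an infinite field, of any characteristic unless we say otherwise. Let $G=SL_2$, $\PP=\PP^1$, $X=\PP\times\dots\times\PP$ with $n$ factors, and $V=H^0(\PP,\OC(1))$. We write $\OC(\sum a_kx_k)$ for the line bundle of degree $a_k$ in the coordinate $x_k$. On its sections over $\A^n$ the Lie algebra acts by
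\[ \dup(1)=-\textstyle\sum a_kx_k,\qquad \dhh(1)=-\sum a_k,\qquad \ddown(1)=0. \]
The $G(\Bbbk)$-translates of $\A^n$ cover $X$, and we call them \emph{charts}. We write $M^\circ$ for the sections of a sheaf $M$ over the chart $\A^n$.

\subsection{Constant sheaves}

\begin{defn}
A coherent sheaf on $T\times\PP$ is \emph{constant} along $\PP$ if it has the form $N\boxtimes\OC$.
\end{defn}

\begin{lem}\label{lem:const}
Kernels, cokernels and extensions of constant sheaves are constant. Constancy can be tested after pushing forward along a finite map $T\to T'$. We have $\Ext^*(N\boxtimes\OC(1),N'\boxtimes\OC)=0$. A sheaf on $X$ which is constant along every coordinate is a trivial bundle.
\end{lem}

\begin{proof}
Since $H^*(\PP,\OC)=\Bbbk$, the exact functor $\pr^*$ induces isomorphisms on all $\Ext$ groups. A sheaf $M$ is constant exactly when $\pr^*\pr_*M\to M$ is invertible, and a finite pushforward detects this. The vanishing comes from $H^*(\PP,\OC(-1))=0$. The last claim follows by induction on $n$.
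\end{proof}

\subsection{Equivariant objects}

\begin{lem}\label{lem:core}
In characteristic zero, if $M$ is an equivariant vector bundle on $X$, then the core of $M^\circ$ is $H^0(X,M)$.
\end{lem}

\begin{proof}
Global sections form a finite-dimensional subrepresentation. In the coordinates $t_k=1/x_k$ we have $\dup=-\sum\partial/\partial t_k$, so $\dup$ raises the order of any pole along $x_k=\infty$. Hence a section killed by a power of $\dup$ has no poles.
\end{proof}

Consider coherent modules over an equivariant sheaf of algebras on a projective $G$-variety. Let $\CC$ be a full subcategory which is stable under $G(\Bbbk)$, is closed under finite sums, kernels and cokernels, and consists of vector bundles. It has finite length. Let $\CC^G$ be the category of equivariant modules whose underlying module lies in $\CC$.

\begin{lem}\label{lem:equiv}
For $M\in\CC^G$, the socle of $M$ in $\CC$ is an equivariant subsheaf. Suppose that each simple object $D$ of $\CC$ has an equivariant structure and satisfies $\End(D)=\Bbbk$. Then every object of $\CC^G$ is filtered by objects $U\ot D$ with $U\in\Rep G$, and $K_0(\CC^G)$ is free over $\Lambda$ on the classes $[D]$.
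\end{lem}

\begin{proof}
The socle is a subbundle stable under the dense subgroup $G(\Bbbk)$. The evaluation map $\Hom_\CC(D,M)\ot D\to M$ is injective and equivariant. So the simple objects of $\CC^G$ are the $U\ot D$ with $U$ simple, and these are pairwise non-isomorphic.
\end{proof}

\section{Jordan--H\"older filtrations for the Hecke category}\label{sec:hecke}

We use three standard facts about Bott--Samelson bimodules for the action of $S_n$ on $\Bbbk^n$ \cite{Soe,EKho,EW,Abe}. They are described by the diagrammatic Hecke category. The split Grothendieck ring of Soergel bimodules is the Hecke algebra. Graded ranks of morphism spaces are given by the standard form on the Hecke algebra, which is nondegenerate and independent of $\Bbbk$.

\subsection{Bott--Samelson sheaves}

Use coordinates $(y,x)$ on $X\times X$. For $w\in S_n$ let $Z_w=\{y_{w(k)}=x_k\text{ for all }k\}$, and let $Z$ be the reduced union of these graphs. We regard sheaves on $Z$ as sheaves on $X$ through the finite projection $(y,x)\mapsto x$. In particular $\sHom(M,N)$ means the sheaf on $X$ of $\OC_Z$-linear maps.

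A \emph{bimodule sheaf} is a coherent $\OC_Z$-module $M$ which is torsion-free over $X$. Then $M^\circ$ is an $R$-bimodule. The generic fibre of $M$ is a direct sum indexed by $S_n$. We call the dimension of the summand indexed by $w$ the \emph{rank at $w$}, and the set where it is nonzero the \emph{support}. Write $*$ for convolution, so that $(M*N)^\circ=M^\circ\ot_RN^\circ$. The unit is $\one=\OC_{Z_e}$.

Let $\pi\colon X\times X\to X/s_i\times X$ be the quotient map. It is flat of degree two, with relative dualizing sheaf $\OC(y_i+y_{i+1})$, since $\mathrm{Sym}^2\PP$ is the projective plane. Put
\[ \Theta_i=\pi^*\pi_*,\qquad B_i=\OC_{Z_e\cup Z_{s_i}}(y_i),\qquad\text{so that}\qquad B_i*M=(\Theta_iM)(y_i). \]
The functor $\Theta_i$ is exact and preserves bimodule sheaves. Convolutions of the $B_i$ are called \emph{Bott--Samelson sheaves}. They are equivariant, and they restrict to the usual graded Bott--Samelson bimodules.

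\begin{lem}\label{lem:match}
The resulting $\sltwo$ action on morphisms of Bott--Samelson bimodules is that of \cite[Definition 5.2]{EQ}.
\end{lem}

\begin{proof}
Both actions satisfy the two Leibniz rules, and they agree on polynomials. Both lowering operators kill the other generators, for degree reasons.

In $B_i^\circ$ we have $\dup(1\ot1)=-x_i\ot1$. It follows that $\dup$ multiplies the dot $f\ot g\mapsto fg$ by $x_i$, and the dot $1\mapsto x_i\ot1-1\ot x_{i+1}$ by $x_{i+1}$. It inserts $-x_i$ between the legs of the split. By the identity $[\dup,\partial_i]=-(x_i+x_{i+1})\partial_i$ for the Demazure operator, it inserts $-x_{i+1}$ between the legs of the merge. These are the formulas of \cite{EQ}.

Let $\delta$ be the difference of the two raising operators, and let $f$ be a $2m$-valent vertex. The composite of $f$ with a dot on an incoming strand can be rewritten with dots and trivalent vertices. So $\delta(f)$ kills the images of all these dots, and it factors through the standard bimodule of length $m$. A nonzero map of this kind has degree at least $2m>2$. Hence $\delta(f)=0$.
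\end{proof}

\subsection{Definition of the abelian category}

For $1\le k,m\le n$, let $M^k_{\le m}\subset M$ consist of the sections supported on $\{w\mid w(k)\le m\}$, and put $\gr^k_mM=M^k_{\le m}/M^k_{\le m-1}$. This is a torsion-free sheaf on
\[ \bigcup_{w(k)=m}Z_w\;\cong\;Z'\times\PP . \]
Here $Z'$ is the analogue of $Z$ for $S_{n-1}$, and the coordinate on $\PP$ is $x_k=y_m$. We denote the remaining left coordinates, in order, by $y'_1,\dots,y'_{n-1}$.

Let $\Omega_k\subset X$ be the open set where $x_k$ differs from all the other coordinates. Over $\Omega_k$ the unions above are disjoint for different $m$, so
\begin{equation}\label{eq:omega}
M=\textstyle\bigoplus_m\gr^k_mM\quad\text{over }\Omega_k .
\end{equation}
Note that $\Omega_k$ meets every line in the direction $x_k$.

A \emph{wall} is a pair $(w,t)$, where $t=(k\ l)$ with $k<l$ and $w(k)>w(l)$. Thus $wt<w$. Let $O$ be the local ring of $X$ along $x_k=x_l$, with uniformizer $\alpha$. The local ring of $Z$ at the generic point of $Z_w\cap Z_{wt}$ is
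\[ O_{w,wt}=\{(f,g)\in O^2\mid f\equiv g \bmod\alpha\}. \]
Localize $M$ at this point. Let $M_w$ and $M^w$ be its intersection with, and its projection to, the summand $w$ of the generic fibre. The localization is the fibre product of $M^w$ and $M^{wt}$ over $M^w/M_w$, which is killed by $\alpha$. By lifting bases we see that it is a direct sum of copies of $O_{w,wt}$ and of its two quotients $O_w$ and $O_{wt}$.

\begin{defn}
Let $\CC_n$ be the category of bimodule sheaves $M$ such that:
\begin{itemize}
\item[(C)] each $\gr^k_mM$ is constant along $x_k$;
\item[(W)] at each wall $(w,t)$ there is no summand $O_w$. Equivalently, $M_w=\alpha M^w$.
\end{itemize}
\end{defn}

By Lemma \ref{lem:const}, an object of $\CC_n$ is a trivial bundle on $X$. By (C) and \eqref{eq:omega}, each $\gr^k_mM$ is a vector bundle. Condition (W) is the familiar behaviour of Soergel bimodules in codimension one \cite{Soe}.

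\begin{prop}\label{prop:abelian}
Let $M\in\CC_n$, and let $S\subset M$ be an $\OC_Z$-submodule which is a trivial bundle on $X$. Then $S$ and $M/S$ lie in $\CC_n$. Consequently $\CC_n$ is closed under kernels and cokernels. The functors $\gr^k_m$ are exact on $\CC_n$.
\end{prop}

\begin{proof}
The quotient $M/S$ is a trivial bundle. The map $M^k_{\le m}\to M/S$ has kernel $S^k_{\le m}$, and its kernel, image and cokernel are constant along $x_k$. The cokernel is torsion-free over $\Omega_k$ by \eqref{eq:omega}, hence everywhere. So the image is $(M/S)^k_{\le m}$. This proves (C) for $S$ and $M/S$, and the exactness of $\gr^k_m$.

At a wall, $M^w$ is the localization of $\gr^k_{w(k)}M$, and $M_w$ is that of $\gr^l_{w(l)}M$. The number of summands $O_w$ equals the rank at $w$ minus the length of $M^w/M_w$. By the snake lemma it is additive in our sequence, which gives (W).

Finally, kernels and images of maps between trivial bundles on $X$ are trivial bundles.
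\end{proof}

\begin{lem}\label{lem:gr}
Fix $k$ and write $\gr_m=\gr^k_m$. Let $M$ be a bimodule sheaf. For $m\ne i,i+1$ we have $\gr_m\Theta_iM=\Theta_i\gr_mM$. Moreover there is a natural extension $0\to\gr_iM\to Q\to\gr_{i+1}M\to0$ of sheaves on $Z'\times\PP$ with
\[ \gr_{i+1}\Theta_iM\cong Q,\qquad \gr_i\Theta_iM\cong Q(-x_k-y'_i). \]
\end{lem}

\begin{proof}
For $m\ne i$ the set $\{w\mid w(k)\le m\}$ is stable under left multiplication by $s_i$, so $(\Theta_iM)_{\le m}=\Theta_i(M_{\le m})$. This gives the first claim.

Let $H_m=\{y_m=x_k\}$. The map $\pi$ sends each of $H_i$ and $H_{i+1}$ isomorphically onto a divisor $H$, and $\pi^{-1}H=H_i\cup H_{i+1}$. Put $Q=\pi_*(M_{\le i+1}/M_{\le i-1})$. Being torsion-free, it is a sheaf on $Z'\times\PP\subset H$. Now tensor $Q$ with the sequence of $H$-flat sheaves
\[ 0\to\OC_{H_i}(-x_k-y_{i+1})\to\OC_{\pi^{-1}H}\to\OC_{H_{i+1}}\to0. \qedhere\]
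\end{proof}

In applying the lemma, note that $(y_i,y_{i+1})$ equals $(x_k,y'_i)$ on $H_i$ and $(y'_i,x_k)$ on $H_{i+1}$.

\begin{prop}\label{prop:Bi}
The functor $B_i*-$ preserves $\CC_n$. Hence all Bott--Samelson sheaves lie in $\CC_n$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:gr},
\begin{equation}\label{eq:grB}
\gr_{i+1}(B_i*M)\cong Q(y'_i),\qquad \gr_i(B_i*M)\cong Q(-y'_i).
\end{equation}
Both are constant along $x_k$. On the other graded pieces $B_i$ involves only the coordinates $y'$. This proves (C).

For (W), localize along $x_k=x_l$, where line bundles are trivial. Then $M$ is a sum of modules $O_u$ and $O_{ut,u}$ with $u<ut$. If $s_iu=ut$, then $\Theta_i$ sends these to $O_{ut,u}$ and $O_{ut,u}^{\oplus2}$. Otherwise $\pi$ is \'etale at the point in question, and $\Theta_i$ sends either module to the sum of itself and its translate by $s_i$. In this case $s_iu<s_iut$, so (W) is preserved.
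\end{proof}

\subsection{Adding and removing a strand}

Let $\CC_n^{\ge j}$ consist of the objects supported on $\{w\mid w(n)\ge j\}$. For $N\in\CC_{n-1}$, place $N\boxtimes\OC$ on $\{y_n=x_n\}$. The result clearly lies in $\CC_n^{\ge n}$. Define exact functors $I_j\colon\CC_{n-1}\to\CC_n^{\ge j}$, and $r_j$ on $\CC_n^{\ge j}$, by
\[ I_jN=B_j*\dots*B_{n-1}*(N\boxtimes\OC),\qquad r_jM\boxtimes\OC=(\gr^n_jM)(y'_j+\dots+y'_{n-1}). \]
Repeated use of \eqref{eq:grB} gives $r_jI_jN\cong N$. Also $r_jM=0$ exactly when $M\in\CC_n^{\ge j+1}$.

\begin{lem}
For $M\in\CC_n^{\ge j}$ we have $r_jM\in\CC_{n-1}$.
\end{lem}

\begin{proof}
The sheaf $K=\gr^n_jM$ is a subsheaf of $M$, and a direct summand over $\Omega_n$. The generic points of the divisors $x_k=x_l$ with $k,l<n$ lie in $\Omega_n$, so (W) is inherited.

For (C), fix $k<n$ and $m\ne j$. Put $E=\gr^k_mK$, and let $F\subset\gr^k_mM$ consist of the sections supported on $\{w(n)=j\}$. Then $E\subset F$. The sheaf $F$ is reflexive, and constant along $x_k$. The sheaf $E$ is constant along $x_n$ and is a summand of $\gr^k_mM$ over $\Omega_n$, so it is a vector bundle.

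By \eqref{eq:omega} we have $E=F$ over $\Omega_k\cup\Omega_n$. The only divisor in the complement of this set is $x_k=x_n$. Localize there, at some $w$ with $w(k)=m$ and $w(n)=j$, and let $t=(k\ n)$. If $m<j$, then $wt$ is outside the support of $M$, so $E=F$. If $m>j$, then $(w,t)$ is a wall and $E=M_w=\alpha M^w=\alpha F$. By reflexivity,
\[ E=F\quad(m<j),\qquad E\cong F(-x_k-x_n)\quad(m>j). \]
The twist in the definition of $r_j$ is $\OC(y_{j+1}+\dots+y_n)$. It involves $y_m=x_k$ exactly when $m>j$. So the twisted sheaf is constant along $x_k$ in both cases.
\end{proof}

\begin{thm}\label{thm:adj}
For $M\in\CC_n^{\ge j}$ and $N\in\CC_{n-1}$ there is a natural isomorphism
\[ H^*(\sHom(M,I_jN))\cong H^*(\sHom(r_jM,N)). \]
In particular $I_j$ is right adjoint to $r_j$.
\end{thm}

\begin{proof}
By duality for $\pi$, the functor $B_i*-$ has the $\OC_X$-linear left adjoint $A_iM=\Theta_i(M(y_{i+1}))$. All filtrations in this proof are those for $k=n$. Define
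\[ M^{(j)}=M,\qquad M^{(i+1)}=A_iM^{(i)}\big/(A_iM^{(i)})_{\le i}. \]
The sheaf $I_{i+1}N$ is torsion-free and supported on $\{w(n)\ge i+1\}$, so $\sHom(M^{(i)},I_iN)=\sHom(M^{(i+1)},I_{i+1}N)$. Therefore
\[ \sHom(M,I_jN)\cong\sHom(M^{(n)},N\boxtimes\OC). \]

By Lemma \ref{lem:gr} and induction, $\gr_mM^{(i)}$ is constant along $x_n$ for $m>i$. The same lemma gives exact sequences
\[ 0\to(\gr_iM^{(i)})(y'_i)\to\gr_{i+1}M^{(i+1)}\to(\gr_{i+1}M^{(i)})(x_n)\to0. \]
Each right-hand term is a constant sheaf twisted by $\OC(x_n)$. Combining these sequences, we obtain
\[ 0\to r_jM\boxtimes\OC\to M^{(n)}\to C\boxtimes\OC(1)\to0 \]
for some sheaf $C$ on $Z'$. This splits by Lemma \ref{lem:const}. Hence
\[ \sHom(M,I_jN)\cong\big(\sHom(r_jM,N)\boxtimes\OC\big)\oplus\big(\sHom(C,N)\boxtimes\OC(-1)\big), \]
and the second summand has no cohomology.
\end{proof}

\subsection{The simple objects}

Write $w=s_j\cdots s_{n-1}w'$ with $j=w(n)$ and $w'\in S_{n-1}$, and define $\nabla_w=I_j\nabla_{w'}$ recursively, starting from $\one$ for $n=1$. This is the Bott--Samelson sheaf of a reduced expression for $w$, which we call the \emph{normal expression}. Recall that for any reduced expression, $\BS(\uw)$ is supported on $\{y\le w\}$ and has rank one at $w$.

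\begin{thm}\label{thm:simples}
The socle $D_w$ of $\nabla_w$ is simple and has rank one at $w$. The $D_w$ are a complete list of pairwise non-isomorphic simple objects of $\CC_n$. They are equivariant, and $\End(D_w)=\Bbbk$. For any reduced expression $\uw$, the sheaf $\BS(\uw)$ has the composition factor $D_w$ once, and its other factors are $D_y$ with $y<w$.
\end{thm}

\begin{proof}
We use induction on $n$. The category $\CC_1$ consists of trivial bundles. If $0\ne T\subset\nabla_w$, then $r_jT\ne0$ by Theorem \ref{thm:adj}. So $r_jT$ contains the socle $D_{w'}$ of $\nabla_{w'}$, and $T$ has positive rank at $w$. As $\nabla_w$ has rank one at $w$, its socle is simple. Since $w$ is the largest element in the support of $D_w$, these objects are distinct.

Let $S$ be simple, and take the largest $j$ with $S\in\CC_n^{\ge j}$. Then $r_jS\ne0$ has a simple quotient $D_{w'}\subset\nabla_{w'}$. By adjunction $S$ embeds in $I_j\nabla_{w'}$, so it is on our list.

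The finite-dimensional division algebra $\End(D_w)$ acts on the generic fibre at $w$. So it embeds in $\Bbbk(X)$, and equals $\Bbbk$. Equivariance is Lemma \ref{lem:equiv}. The last claim follows by comparing supports and ranks.
\end{proof}

\begin{cor}\label{cor:exc}
Write $y\prec w$ if $y(k)>w(k)$ at the largest $k$ where they differ. Then $H^*(\sHom(\nabla_y,\nabla_w))$ is zero for $y\prec w$, and is $\Bbbk$ for $y=w$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:adj} with $j=w(n)$. Either $r_j\nabla_y=0$, or $r_j\nabla_y=\nabla_{y'}$ and induction applies.
\end{proof}

\subsection{Splitting on a chart}

We must still show that the $D_w^\circ$ are Soergel bimodules.

\begin{lem}\label{lem:exact}
For a Bott--Samelson bimodule $B$, the functor $M\mapsto\Hom(B,M^\circ)$ is exact on $\CC_n$.
\end{lem}

\begin{proof}
Tensoring with $B_i^\circ$ is self-adjoint, so by Proposition \ref{prop:Bi} we may take $B=R$. It is enough to show that a surjection $M\to N$ in $\CC_n$ induces a surjection $M_e\to N_e$ on the subsheaves supported on $Z_e$.

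Put $U_k=\Omega_1\cap\dots\cap\Omega_k$ and $U_0=X$. Surjectivity is clear over $U_n$, where the graphs are disjoint. Assume it over $U_k$. Over $U_{k-1}$, the union of the $Z_w$ with $w$ fixing $1,\dots,k-1$ is open and closed in $Z$, and these $w$ satisfy $w(k)\ge k$. So over $U_{k-1}$ our map is identified with $(\gr^k_kM)_e\to(\gr^k_kN)_e$. The cokernel of the latter map is constant along $x_k$, and vanishes over $U_k$. Every line in the direction $x_k$ through a point of $U_{k-1}$ meets $U_k$. So the cokernel vanishes over $U_{k-1}$.
\end{proof}

\begin{thm}\label{thm:split}
The functor $M\mapsto M^\circ$ sends exact sequences in $\CC_n$ to split sequences, and objects of $\CC_n^G$ to Soergel bimodules. The category $\CC_n$ is closed under convolution. The induced map from $K_0(\CC_n^G)$ to the Hecke algebra is injective, and its image is the $\Lambda$-subalgebra generated by the $b_s$.
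\end{thm}

\begin{proof}
Call $M$ \emph{good} if $M^\circ$ is a summand of a finite sum of Bott--Samelson bimodules. By Lemma \ref{lem:exact}, a sequence with good quotient splits over $\A^n$. In particular extensions of good objects are good. By induction on the Bruhat order, $\nabla_w/D_w$ is good. Hence $D_w^\circ$ is a summand of $\nabla_w^\circ$, and $D_w$ is good. So all objects are good. For equivariant objects, splittings can be taken homogeneous.

Objects of $\CC_n$ are now seen to be locally free over both copies of $X$, so convolution is exact in each variable. Let $N\in\CC_n$. By induction $(\nabla_w/D_w)*N$ is an iterated extension of objects of $\CC_n$, split on every chart, and such an extension satisfies (C) and (W). So the kernel $D_w*N$ of $\nabla_w*N\to(\nabla_w/D_w)*N$ lies in $\CC_n$. The same remark on extensions gives $M*N\in\CC_n$ for all $M$.

By Lemma \ref{lem:equiv} and unitriangularity, the $[\nabla_w]$ form a $\Lambda$-basis of $K_0(\CC_n^G)$. Their images are linearly independent products of the $b_s$.
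\end{proof}

\section{Decompositions and Grothendieck groups}\label{sec:decomp}

\subsection{Rex moves}

For $M\in\CC_n$, let $\sigma M$ be the dual bundle with its natural $\OC_Z$-action, with the order of both sets of coordinates reversed. Dualizing reverses each support filtration, and relabelling reverses it again, so (C) is preserved. The three modules at a wall are self-dual, and conjugation by $w_0$ preserves the Bruhat order, so (W) is preserved too. Thus $\sigma$ is a duality on $\CC_n$. Duality for $\pi$ exchanges the twists $\OC(y_i)$ and $\OC(y_{i+1})$, so $\sigma(B_i*M)\cong B_{n-i}*\sigma M$.

It follows that $\Delta_w=\sigma\nabla_{w_0ww_0}$ is the Bott--Samelson sheaf of a reduced expression for $w$, and has simple head $D_w$. As $D_w$ occurs only once in $\nabla_w$,
\begin{equation}\label{eq:DN}
\Hom(\Delta_w,\nabla_w)=\Bbbk,\quad\text{and any nonzero map has image }D_w .
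\end{equation}
Such a map is equivariant, because $G$ has no nontrivial characters. For $n=3$ and $w=w_0$ it is a degree zero map $B_2*B_1*B_2\to B_1*B_2*B_1$, so it is a multiple of the $6$-valent vertex. Taking external products and convolutions, we see that every oriented rex move is a morphism in $\CC_n^G$. It is an isomorphism on the generic fibre at $w$.

\begin{proof}[Proof of Theorem \ref{thm:rex}]
We claim that every reduced expression has an oriented path to the normal expression. By induction on length, it suffices to treat a reduced expression consisting of $s_i$ followed by a normal expression. Let the latter begin with $c=s_j\cdots s_{n-1}$. Then $i\neq j$. If $i=j-1$ the expression is normal. If $i<j-1$, commute $s_i$ past $c$. If $i>j$, commutations and one oriented move change $s_ic$ into $cs_{i-1}$. In the last two cases we finish by induction on $n$.

Thus $\nabla_w$ corresponds to the sink. By symmetry $\Delta_w$ corresponds to the source, and \eqref{eq:DN} identifies the image. It is a summand by Theorem \ref{thm:split}. If $w$ is $321$-avoiding, its reduced expressions are related by commutations alone, so the rex move is invertible.
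\end{proof}

\begin{example}
For $n=3$, the sheaf $B_1*B_2*B_1$ has socle $D_{w_0}$ and head $B_1$. The sheaf $B_2*B_1*B_2$ has socle $B_2$ and head $D_{w_0}$. This explains the one-sided behaviour computed in \cite[Example 3.9]{EQ}.
\end{example}

\subsection{Proof of the conjecture}\label{subsec:conj}

In this subsection and the next, $\Bbbk$ has characteristic zero. We recall the language of \cite[\S 3]{EQ}.

An idempotent $e$ of an object $B$ is an \emph{$\sltwo$ submodule idempotent} if $e\,\mathbf x(e)=0$ for all $\mathbf x\in\sltwo$. Since $e[\mathbf x,e]=-e\mathbf x(1-e)$, this says that the sub-bimodule $\ker e$ is $\sltwo$-stable. An \emph{$\sltwo$ decomposition} is a complete orthogonal sequence $e_1,\dots,e_r$ whose partial sums are submodule idempotents. It is an \emph{$\sltwo$-antastic filtration} with subquotients $U_k\ot D_{y_k}$ if, for each $k$, there are projection maps $B\to D_{y_k}$ which lie in the core modulo $e_1+\dots+e_{k-1}$, and which identify $\Hom(B,-)e_k$ with $\Hom(U_k\ot D_{y_k},-)$ as a functor to $\sltwo$ representations. The \emph{cofibrant Karoubi envelope} is obtained from the objects $U\ot\BS(\underline x)$ by the two-out-of-three principle, applied to the sequences defined by submodule idempotents.

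Call a graded free right $R$-module \emph{balanced} if the degrees of a homogeneous basis add up to zero. The objects $U\ot\BS(\underline x)$ are balanced. By additivity, so is every object of the cofibrant Karoubi envelope.

\begin{lem}\label{lem:balanced}
Let $M\in\CC_n^G$. A balanced $\sltwo$-stable bimodule summand $K\subset M^\circ$ is the restriction of a subobject of $M$.
\end{lem}

\begin{proof}
We have $M^\circ=H\ot R$, where $H=H^0(M)$. Let $K$ have rank $r$, and let $\xi\in\bigwedge^rH\ot R$ be a homogeneous generator of $\bigwedge^rK$. Then $\ddown\xi=0$ and $\dup\xi=(\sum c_kx_k)\xi$ for some scalars $c_k$. The relation $[\ddown,\dup]=\dhh$ gives $\sum c_k=\deg\xi=0$. Comparing the highest powers of $x_k$ in the formula for $\dup\xi$ shows that $c_k$ is the degree of $\xi$ as a polynomial in $x_k$. So all $c_k$ vanish, and $\xi$ is constant. Hence $K=H'\ot R$ for a subspace $H'\subset H$. By density $H'\ot\OC_X$ is an $\OC_Z$-submodule, and Proposition \ref{prop:abelian} applies.
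\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The bimodules of the theorem are the $D_w^\circ$. Let $B$ be a Bott--Samelson sheaf. Lemma \ref{lem:equiv} and Theorem \ref{thm:simples} give an equivariant filtration $B=F^0\supset\dots\supset F^r=0$ with $F^{k-1}/F^k\cong U_k\ot D_{y_k}$. By Theorem \ref{thm:split} it has a graded splitting over $\A^n$. The resulting idempotents satisfy $\ker(e_1+\dots+e_k)=(F^k)^\circ$, so they form an $\sltwo$ decomposition.

The quotient of $\Hom(B^\circ,-)$ by $\Hom(B^\circ,-)(e_1+\dots+e_{k-1})$ is $\Hom((F^{k-1})^\circ,-)$. Its submodule $\Hom(U_k\ot D^\circ_{y_k},-)$ is the $k$-th subquotient. The projection maps span a copy of $U_k^*$ in $\Hom((F^{k-1})^\circ,D^\circ_{y_k})$, so they lie in the core. This proves (1).

The first part of (2) is in Theorem \ref{thm:simples}. By induction and the two-out-of-three principle, it places $D_w^\circ$ in the cofibrant Karoubi envelope. For the second part, let $K_{\uw}\subset\BS(\uw)$ be the largest subobject of rank zero at $w$. The socle of $\BS(\uw)/K_{\uw}$ is isomorphic to $D_w$, and we choose the filtration so that this is the subquotient $D_{\uw}$.

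Let $\phi\colon\BS(\uw)\to\BS(\uw')$ be a commutation or an oriented braid move. It is a morphism in $\CC_n^G$ which is invertible on the generic fibre at $w$. So $\phi^{-1}(K_{\uw'})=K_{\uw}$, and $\phi$ induces an isomorphism $D_{\uw}\to D_{\uw'}$. The opposite move $\psi$ satisfies $\phi\psi\phi=\phi$. So $\psi\phi$ is the identity modulo $\ker\phi\subset K_{\uw}$, and $\psi$ gives the inverse isomorphism. Any two reduced expressions are joined by such moves.

For (3), let $e$ be a submodule idempotent of $D_w^\circ$ with balanced image. Then $\ker e$ is balanced as well. By Lemma \ref{lem:balanced} and the simplicity of $D_w$, we have $e=0$ or $e=1$. The last claim follows from supports.
\end{proof}

\begin{rem}\label{rem:unbalanced}
We have $B_i*B_i\cong V\ot B_i$. The tautological subbundle $\OC(-x_1)\subset V\ot\OC$ gives an $\sltwo$-stable summand of its restriction to $\A^n$, and this summand is not balanced. This is the reason for Remark \ref{rem:indec}.
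\end{rem}

\subsection{The triangulated category}

Let $\EC_n$ be the category of equivariant bimodule sheaves $M$ such that $M^\circ$ is a Soergel bimodule. Declare a short exact sequence to be admissible if it splits over $\A^n$ as a sequence of bimodules. It then splits on every chart. This makes $\EC_n$ an exact category on which convolution is biexact, so $D^b(\EC_n)$ is monoidal.

\begin{defn}
Let $\TC_n\subset D^b(\EC_n)$ be the triangulated subcategory generated by the objects $U\ot\BS(\underline x)$.
\end{defn}

\begin{proof}[Proof of Theorem \ref{thm:basis}(1) and (2)]
By Theorem \ref{thm:split}, $\CC_n^G$ is a full abelian subcategory of $\EC_n$ whose short exact sequences are admissible. It is closed under admissible extensions, and it has no negative extensions in $D^b(\EC_n)$. By \cite[Proposition 1.3.13]{BBD} it is the heart of a bounded $t$-structure on the triangulated category it generates. By unitriangularity, that category is $\TC_n$, and it is already generated by the $U\ot\nabla_w$. So $K_0(\TC_n)=K_0(\CC_n^G)$, and (2) follows from Theorem \ref{thm:split} and Lemma \ref{lem:equiv}.

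For $M,N\in\EC_n$ we claim that
\[ \Hom_{D^b(\EC_n)}(M,N[a])\cong H^a(X,\sHom(M,N))^G . \]
Both sides are $\delta$-functors of $N$, and they agree for $a=0$. The left side is Yoneda Ext, so it is effaceable. The right side is effaced by the admissible embedding $N\to H^0(L)^*\ot L\ot N$, for a sufficiently ample line bundle $L$ on $X$. This proves the claim. The semiorthogonal decomposition now follows from Corollary \ref{cor:exc}.
\end{proof}

In view of Lemma \ref{lem:core}, morphisms in $\TC_n$ are computed by a derived version of the core.

\subsection{Reduction modulo $p$}

\begin{proof}[Proof of Theorem \ref{thm:basis}(3)]
By Theorem \ref{thm:rex} we may compute $d_w$ over $\Q$. The sheaf $\nabla_w$ is defined over $\Z$, where it is the trivial bundle on $V_\Z^{\ot\ell(w)}$. Intersecting this lattice with $H^0(D_w)$ gives an exact sequence $0\to M'\to\nabla_w\to M''\to0$ of equivariant sheaves over $\Z$, all of them trivial bundles. Let $\Bbbk$ be an infinite field of characteristic $p$. By Proposition \ref{prop:abelian}, the base change to $\Bbbk$ is a sequence in $\CC_n^G$.

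Let $B$ be a Bott--Samelson bimodule, and let $M$ be $M'$ or $M''$. In each degree $a$, the space $\Hom^a(B,M^\circ)$ is the kernel of an integer matrix. So its dimension over $\Bbbk$ is at least its dimension over $\Q$. By Theorem \ref{thm:split}, over either field the dimensions for $M'$ and $M''$ add up to $\dim\Hom^a(B,\nabla_w^\circ)$, which does not depend on the field. So equality holds.

Hence the Soergel bimodule $(M'_\Bbbk)^\circ$ has class $d_w$. It is a summand of $\nabla_w^\circ$ of rank one at $w$, and the claim follows.
\end{proof}

\section{Jordan--H\"older filtrations for KLR algebras}\label{sec:KLR}

\subsection{Reminders, and the sheaf of algebras}

Fix a quiver without loops, with $a_{ij}$ arrows from $i$ to $j$, and put $i\cdot j=2\delta_{ij}-a_{ij}-a_{ji}$. Let $\nu=\sum\nu_ii$ have height $n$. The KLR algebra $R_\nu$ acts faithfully on $\bigoplus_{\uj}\Bbbk[x_1,\dots,x_n]1_{\uj}$, where $\uj$ runs over the words of weight $\nu$. The crossing $\psi_k1_{\uj}$ acts by the Demazure operator $\partial_k$ if $j_k=j_{k+1}$. Otherwise it acts by $f\mapsto s_k\big((x_k-x_{k+1})^{a_{j_kj_{k+1}}}f\big)$. We write $1_{i*}$ and $1_{*i^a}$ for the sums of the idempotents of words beginning with $i$, or ending with $a$ letters $i$.

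From \cite{KL1,KL2,Rou} we use the basis theorem, the Mackey filtration, and the isomorphism of the Grothendieck ring of graded projectives with the integral form of $U_q^+(\mathfrak g)$. We also use the following fact from \cite[\S 3.2]{KL1}, whose proof applies in every type.
\begin{itemize}
\item[(KL)] If $L$ is a simple graded right $R_\mu$-module with $L1_{*i^{b+1}}=0$, then $L1_{*i^b}$ is zero or simple over $R_{\mu-bi}\ot R_{bi}$.
\end{itemize}

Let $Y_\nu=\prod_i\mathrm{Sym}^{\nu_i}\PP$. Its charts are the images of the charts of $X$. Each word gives a finite flat map $\pi_{\uj}\colon X\to Y_\nu$ and a line bundle
\[ \LC_{\uj}=\OC\Big(\sum_{k<l}(\delta_{j_kj_l}-a_{j_kj_l})\,x_k\Big). \]
Let $\AC_\nu\subset\sEnd(\bigoplus\pi_{\uj*}\LC_{\uj})$ be the sheaf of algebras generated by the following $G$-stable subsheaves.
\begin{itemize}
\item The functions $\OC_X1_{\uj}$.
\item For $j_k\ne j_{k+1}$, the line bundle $\OC((j_k\cdot j_{k+1})x_k)\,\psi_k1_{\uj}$. Here $x_k-x_{k+1}$ is read as the invariant section of $\OC(x_k+x_{k+1})$, and the twist is the one which makes $\psi_k$ map $\LC_{\uj}$ to $\LC_{s_k\uj}$.
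\item For $j_k=j_{k+1}$, all $\OC_{X/s_k}$-linear endomorphisms of $\LC_{\uj}$. Modulo functions, these form the line bundle $\OC(2x_k)\,\psi_k1_{\uj}$.
\end{itemize}
Then $\AC_\nu$ is equivariant and $\AC_\nu^\circ=R_\nu$. Differentiating, we find $\ddown(\psi_k)=0$, and
\[ \dup(\psi_k1_{\uj})=\begin{cases}-(j_k\cdot j_{k+1})\,x_k\psi_k1_{\uj}& j_k\neq j_{k+1},\\ -(x_k\psi_k+\psi_kx_{k+1})1_{\uj}& j_k=j_{k+1}.\end{cases} \]
In simply laced type this is \cite[Definition 4.3]{EQ}.

The line bundle of a concatenated word differs from the external product by a line bundle coming from $Y_\mu\times Y_\lambda$. So $\AC_\mu\boxtimes\AC_\lambda$ embeds equivariantly in $\AC_{\mu+\lambda}$, and there is a biexact induction product $\circ$. Let $E_i=\AC_i=\OC_\PP$, and let $E_i^{(a)}=\pi_*\LC_{i^a}$. The monomials $\prod x_k^{b_k}$ with $b_k\le a-k$ form a basis of the polynomial ring over the symmetric polynomials. So $E_i^{(a)}$ is the trivial bundle on $H^0(\LC_{i^a})$, and
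\[ E_i^{\circ a}=\sEnd(E_i^{(a)})\cong H^0(\LC_{i^a})^*\ot E_i^{(a)} . \]
The multiplicity space has character $[a]!$.

\subsection{Left and right restriction}

Put $\Res^L_jM=1_{j*}M$ and $\Res^R_jM=1_{*j}M$. These are modules over $\AC_{\nu-j}\boxtimes\OC_\PP$, and we call the coordinate of the separated strand $x$. Let $\nu=\mu+i$, and let $N$ be an $\AC_\mu$-module. Keeping track of the line bundles attached to crossings, the Mackey filtrations read
\begin{gather}
0\to(\Res^L_jN)\circ E_i\to\Res^L_j(N\circ E_i)\to\delta_{ij}\,N\boxtimes\OC(i\cdot\mu)\to0,\label{eq:ML}\\
0\to\delta_{ij}\,N\boxtimes\OC\to\Res^R_j(N\circ E_i)\to(\Res^R_jN)\circ\big(E_i\ot\OC(i\cdot j)\big)\to0.\label{eq:MR}
\end{gather}
The quotients are generated by $\psi_1\cdots\psi_{n-1}$ and by $\psi_{n-1}$ respectively. In \eqref{eq:MR} the twist is on the strand of $E_i$, and does not involve $x$.

As in \cite{LV}, the projection in \eqref{eq:ML} induces an isomorphism
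\begin{equation}\label{eq:coind}
\Hom(M,N\circ E_i)\cong\Hom\big(\Res^L_iM,\;N\boxtimes\OC(i\cdot\mu)\big).
\end{equation}
To see this, note that $1_{i*}R_\nu$ and $R_\nu1_{*i}$ have the bases $\{\psi_1\cdots\psi_{k-1}\}$ and $\{\psi_l\cdots\psi_{n-1}\}$ over $R_\mu[x]$. The product of two basis elements projects to the generator if $k=l$, and to zero if $k<l$. So the map from the induced module to the coinduced module is unitriangular on each chart.

The two restrictions are compared by the intertwiners of \cite{KKK}. Let $\varphi_k=\psi_k$ on unequal colors, and $\varphi_k=1-(x_k-x_{k+1})\psi_k$ on equal colors, where it acts as $s_k$. In the polynomial representation, $\rho=\varphi_1\cdots\varphi_{n-1}1_{*i}$ multiplies by $\prod_l(x_l-x)^{a_{j_li}}$ and then moves $x$ to the front. So it commutes with $R_\mu[x]$. Comparing the line bundles $\LC_{\uj i}$ and $\LC_{i\uj}$, we obtain a map
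\begin{equation}\label{eq:rho}
\rho\colon\Res^R_iM\ot\big(\mathcal N\boxtimes\OC(i\cdot\mu-\mu_i)\big)\to\Res^L_iM
\end{equation}
for a line bundle $\mathcal N$ on $Y_\mu$. Each $\varphi_k^2$ is a power of $x_k-x_{k+1}$ up to sign. So $\rho$ is invertible wherever $x$ differs from the other coordinates.

\subsection{Definition of the abelian category}

Let $\BC_\nu$ be the category of coherent $\AC_\nu$-modules $M$ such that every $\Res^R_jM$ is constant along $x$. For $\nu=0$ this is the category of finite-dimensional vector spaces. By Lemma \ref{lem:const}, $\BC_\nu$ is closed under kernels, cokernels and extensions. By \eqref{eq:MR}, these categories are preserved by $-\circ E_i$.

\begin{lem}
For $M\in\BC_\nu$, each $1_{\uj}M$ is a vector bundle on $X$. Hence $\BC_\nu$ has finite length.
\end{lem}

\begin{proof}
Consider the dimension of the fibre at a geometric point. It does not change if we replace the last coordinate by a general value. By \eqref{eq:rho}, it does not change if we then move this coordinate and its color to the front. After $n$ such steps we are back at the word $\uj$, and at a general point. So the fibre dimension is constant.
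\end{proof}

\begin{defn}
Let $\CC_\nu$ be the Serre subcategory of $\BC_\nu$ generated by the products $E_{j_1}\circ\dots\circ E_{j_n}$.
\end{defn}

This category has finitely many simple objects. Since $G(\Bbbk)$ has no proper subgroup of finite index, it fixes their isomorphism classes.

Let $r_iM$ be the fibre of $\Res^L_iM$ at a $\Bbbk$-point of $\PP$. This is an exact functor $\BC_\nu\to\BC_{\nu-i}$, and it sends $\CC_\nu$ to $\CC_{\nu-i}$ by \eqref{eq:ML}. By translating with $G(\Bbbk)$, we see that the composition factors of $r_iM$ do not depend on the point.

Fix $i$. Let $\CC_\nu^{\ge a}$ be the Serre subcategory generated by the $N\circ E_i^{(a)}$ with $N\in\CC_{\nu-ai}$. Say that $M$ is \emph{$a$-generated} if $M=\AC_\nu1_{*i^a}M$.

\begin{lem}\label{lem:star}
Let $N\in\CC_{\nu-ai}$ be simple.
\begin{enumerate}
\item If $0\ne T\subset N\circ E_i^{(a)}$ is a subobject, then $N$ is a composition factor of $r_i^aT$.
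\item Apart from one copy of $N$, the composition factors of $r_i^a(N\circ E_i^{(a)})$ lie in $\CC^{\ge1}_{\nu-ai}$.
\end{enumerate}
\end{lem}

\begin{proof}
Recall that $E_i^{\circ a}$ is a sum of $a!$ copies of $E_i^{(a)}$. By \eqref{eq:coind}, an inclusion $T\subset N\circ E_i^{\circ a}$ gives a nonzero map $r_iT\to N\circ E_i^{\circ(a-1)}$ at a general point of $\PP$. Now (1) follows by induction. By \eqref{eq:ML}, the class of $r_i^a(N\circ E_i^{\circ a})$ is $a!\,[N]$ plus classes of objects of $\CC^{\ge1}_{\nu-ai}$. This gives (2).
\end{proof}

\subsection{The simple objects}

The next proposition takes the place of Theorem \ref{thm:adj}. It turns a local property into a global morphism.

\begin{prop}\label{prop:key}
Assume that all objects of $\CC_\mu$ are projective on each chart whenever $\mu$ has smaller height than $\nu$. Let $S\in\CC_\nu$ be simple and $a$-generated, with $a\ge1$. Then $S$ embeds in $N\circ E_i^{(a)}$ for some simple $N\in\CC_{\nu-ai}$.
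\end{prop}

\begin{proof}
Put $\mu=\nu-i$ and $m=i\cdot\mu$. It suffices to find a nonzero map $S\to N'\circ E_i$, with $N'\in\CC_\mu$ an $(a-1)$-generated object. Indeed, $S$ then embeds in $S'\circ E_i$ for a composition factor $S'$ of $N'$. By assumption $S'$ is locally a summand of $N'$, so it is $(a-1)$-generated, and we can repeat. In looking for $N'$ we may take $a$ to be maximal.

Let $\FC=\Res^L_iS$, and set $N'=R^1\pr_*\FC(-m-2)$, where $\pr\colon Y_\mu\times\PP\to Y_\mu$. Then $N'\in\BC_\mu$. Twisting by a large reduced divisor of $\Bbbk$-points of $\PP$ kills $R^1\pr_*$, so $N'$ is a quotient of a sum of fibres $r_iS$. These are $(a-1)$-generated, because deleting one letter from a word ending in $i^a$ leaves a word ending in $i^{a-1}$. So $N'$ lies in $\CC_\mu$ and is $(a-1)$-generated. By \eqref{eq:coind} and Serre duality,
\[ \Hom(S,N'\circ E_i)\cong\Hom(\FC,N'\boxtimes\OC(m))\cong\End(N'). \]
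It remains to show that $N'\ne0$.

The support of $S/\AC_\nu1_{*i^{a+1}}S$ in $Y_\nu$ is nonempty, closed and $G$-stable. So it contains the origin, which is the only fixed point of a Borel subgroup. Hence $S$ has a simple quotient module $T$ supported at the origin, with $1_{*i^{a+1}}T=0$ and $1_{*i}T\ne0$. Let $L$ be the right $R_\mu$-module dual to a simple quotient of the $R_\mu[x]$-module $1_{*i}T$. It is supported at the origin, hence gradable, and $L1_{*i^a}=0$. Consider the sheaves on $\PP$
\[ \FC_R=L\ot_{\AC_\mu}\Res^R_iS,\qquad \FC_L=L\ot_{\AC_\mu}\Res^L_iS . \]
The first is a nonzero trivial bundle. By \eqref{eq:rho} we have a map $\rho\colon\FC_R(m-\mu_i)\to\FC_L$, invertible away from $x=0$. Let $c=\mu_i-a+1$. We claim that near $x=0$
\begin{equation}\label{eq:order}
x^c\FC_L\subset\mathrm{Im}\,\rho .
\end{equation}

Put $e=1_{*i^a}$. As $S$ is $a$-generated, $\FC_L$ is generated over $\A^1$ by the elements $l\ot\psi_1\cdots\psi_{k-1}es$, with $l\in L$ and $s\in S^\circ$. Those with $k\le n-a$ vanish, because $e$ moves to the left and kills $l$. For $k>n-a$, the crossings after $\psi_{n-a}$ can be absorbed into $s$. So $\FC_L$ is generated by the elements $l\ot\psi_1\cdots\psi_{n-a}es$ with $l\in L1_{*i^{a-1}}$.

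The product $\varphi_{n-a+1}\cdots\varphi_{n-1}$ is invertible on $eS^\circ$. So the image of $\rho$ contains $l\ot\varphi_1\cdots\varphi_{n-a}es$. Expand this product and move the dots to the left. Terms with a missing crossing vanish, as in the case $k\le n-a$ above. What remains is
\[ \pm\, l\prod_b(x-x_b)\ot\psi_1\cdots\psi_{n-a}es, \]
where $b$ runs over the $c$ strands of color $i$ among the first $n-a$ strands of $R_\mu$. By (KL), the symmetric polynomials of positive degree in these $x_b$ kill $L1_{*i^{a-1}}$. So the product acts as $x^c$, which proves \eqref{eq:order}.

Thus $\FC_L$ modulo torsion is a subsheaf of full rank in $\FC_R(m-\mu_i+c)=\FC_R(m-a+1)$. By right exactness, $L\ot N'=H^1(\FC_L(-m-2))$. This surjects onto $H^1(\FC_R(-a-1))$, which is nonzero because $a\ge1$.
\end{proof}

We can now run an induction modelled on Lusztig's for the canonical basis \cite{Lus}.

\begin{thm}\label{thm:KLRsimples}
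\begin{enumerate}
\item Let $a\geq 1$, and let $N\in\CC_{\nu-ai}$ be simple and not in $\CC^{\ge1}_{\nu-ai}$. Then $N\circ E_i^{(a)}$ has a simple socle $D$, and the quotient by $D$ lies in $\CC_\nu^{\ge a+1}$. For $\nu\ne0$, every simple object of $\CC_\nu$ arises in this way for some $i$, $a$ and $N$.
\item All objects of $\CC_\nu$ are projective on each chart.
\item Each simple object is equivariant and has endomorphism ring $\Bbbk$.
\item The category $\CC=\bigoplus_\nu\CC_\nu$ is closed under $\circ$.
\end{enumerate}
\end{thm}

\begin{proof}
We use induction on the height. For fixed $\nu$ and $i$ we prove the first sentence of (1), and the statements (2) and (3) for $\CC_\nu^{\ge a}$, by descending induction on $a\geq 1$.

Let $M=N\circ E_i^{(a)}$. By Lemma \ref{lem:star}(2), exactly one composition factor $D$ of $M$ has $N$ as a factor of $r_i^aD$. Every other factor $S$ has $r_i^aS\in\CC^{\ge1}_{\nu-ai}$. By Lemma \ref{lem:star}(1), $D$ is the socle.

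The quotient $Q=M/D$ is $a$-generated, and so is any simple quotient $S$ of $Q$. By Proposition \ref{prop:key}, $S\subset N'\circ E_i^{(a)}$ with $N'$ simple. Then $N'$ is a factor of $r_i^aS$, so $N'\in\CC^{\ge1}_{\nu-ai}$ and $S\in\CC_\nu^{\ge a+1}$. By induction $S$ is projective on each chart. So the kernel of $Q\to S$ is locally a summand of $Q$, and is again $a$-generated. Repeating the argument gives $Q\in\CC_\nu^{\ge a+1}$.

On each chart $M$ and $Q$ are projective, so $D$ is too. It is equivariant by Lemma \ref{lem:equiv}. The division algebra $\End(D)$ acts on the image of $r_i^aD$ in $\CC_{\nu-ai}/\CC_{\nu-ai}^{\ge1}$, which is $N$. So $\End(D)\subset\End(N)=\Bbbk$.

If instead $N\in\CC^{\ge1}_{\nu-ai}$, then $N\circ E_i^{(a)}\in\CC_\nu^{\ge a+1}$. So each simple object of $\CC_\nu^{\ge a}$ is one of the $D$ above or lies in $\CC_\nu^{\ge a+1}$. This completes the descending induction. Every simple object of $\CC_\nu$ lies in $\CC_\nu^{\ge1}$ for some $i$, so (1)--(3) follow.

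For (4), let $M'\in\CC$. Then $M'\circ D$ is the kernel of $(M'\circ N)\circ E_i^{(a)}\to M'\circ Q$. It lies in $\CC$ by the same double induction, and $\CC$ is closed under extensions.
\end{proof}

\subsection{The Grothendieck ring}

\begin{proof}[Proof of Theorem \ref{thm:KLR}]
The modules $D_b$ are the restrictions $D^\circ$ of the simple objects of $\CC$. Part (1) follows from Theorem \ref{thm:KLRsimples} and Lemma \ref{lem:equiv}. The same results show that $K_0(\CC^G)$ is free over $\Lambda$ on the simple objects of $\CC$. The relations
\begin{equation}\label{eq:rec}
[D]=[N][E_i^{(a)}]-[Q],\qquad Q\in\CC^{\ge a+1}_\nu,
\end{equation}
show that it is generated as a $\Lambda$-algebra by the $[E_i^{(a)}]$. Let $K=K_0(\CC^G)\ot_\Lambda\Q(q)$. For (2) we must prove that the surjection $K\to U_q^+(\mathfrak g)$ given by $M\mapsto[M^\circ]$ is injective. As $K$ is generated by the $[E_i]$, it suffices to verify the quantum Serre relations in $K$.

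Let $\nu=j+ri$ with $j\ne i$ and $r=1-i\cdot j$. The only word of this weight which does not end in $i$ is $i^rj$. By the Serre relation among projectives, no simple graded $R_\nu$-module is concentrated on this single word. So $R_\nu=R_\nu1_{*i}R_\nu$, and every $\AC_\nu$-module is $1$-generated. By Proposition \ref{prop:key} and \eqref{eq:rec}, we have $K_\nu=K_{\nu-i}[E_i]$. There are $r$ words of weight $\nu-i$, so
\[ \dim K_\nu\le r=\dim U_q^+(\mathfrak g)_\nu . \]
Hence our map is injective in weight $\nu$, and the Serre relation holds in $K$. This proves (2).

For (3) we may work over $\Q$, since the socles in Theorem \ref{thm:KLRsimples} commute with extension of the field. Iterating that theorem, a simple object $D$ is an equivariant subsheaf of a product $M$ of divided powers. This product has an integral form $M_\Z$, whose right restrictions are constant by \eqref{eq:MR}. Put $D_\Z=D\cap M_\Z$. Its right restrictions are constant as well, and $M_\Z/D_\Z$ is flat over $\Z$.

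So over an infinite field $\Bbbk$ of characteristic $p$, the sheaf $D_\Bbbk$ is a subobject of $M_\Bbbk$ in $\BC_\nu$, and therefore lies in $\CC_\nu$. By Theorem \ref{thm:KLRsimples}(2), $D_\Bbbk^\circ$ is a graded projective module. The class of a projective module is determined by the graded dimensions of its word spaces, and by flatness these agree for $D_\Bbbk^\circ$ and $D^\circ$. So $D_\Bbbk^\circ$ has class $d_b$.
\end{proof}

\end{document}
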